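\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\N{\mathcal N}
\def\Q{\mathcal Q}
\def\B{\mathcal B}
\def\eps{\varepsilon}
\def\size{\operatorname{size}}
\def\dist{\operatorname{dist}}

\title[Orthogonal polynomial series in the Szeg\H{o} class]{Almost everywhere convergence of orthogonal polynomial series in the Szeg\H{o} class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Carleson's theorem to expansions in the orthogonal polynomials of an arbitrary Szeg\H{o} measure on $[-1,1]$ (Theorem \ref{main}). No smoothness of the weight and no pointwise bound on the polynomials is assumed.
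\end{abstract}

\maketitle

\section{introduction}

Let $\tau$ be a finite positive measure on $[-1,1]$ with infinite support, and let $p_0,p_1,\dots$ be its orthonormal polynomials. The partial sums of the expansion of $f\in L^2(\tau)$ are
$$s_nf:=\sum_{m=0}^n\langle f,p_m\rangle_{L^2(\tau)}\,p_m.$$
For the Chebyshev weight these are the partial sums of a cosine series, and Carleson's solution of Luzin's problem applies.

\begin{theorem}\label{carleson}\cite{carleson}
If $d\tau=(1-t^2)^{-1/2}dt$, then $s_nf\to f$ almost everywhere for every $f\in L^2(\tau)$.
\end{theorem}

Luzin's problem for orthogonal polynomials asks for which other measures this is true; see \cite{nevai} for background. The positive answers known to us transfer Carleson's theorem by means of transplantation or pointwise information on $p_n$. They cover Legendre and Jacobi weights \cite{gilbert}, \cite{pollard}, generalized Jacobi weights with a Dini continuous factor \cite{badkov}, and other weights regular enough for an equiconvergence theorem \cite{nevai}. We shall work in the following much larger class.

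\begin{definition}
Write $d\tau=v\,dt+d\tau_s$ with $\tau_s$ singular. We call $\tau$ a \emph{Szeg\H{o} measure} if
$$\int_{-1}^1\frac{\log v(t)}{\sqrt{1-t^2}}\,dt>-\infty.$$
\end{definition}

In this class the bounds of M\'at\'e and Nevai \cite{mn} for Christoffel functions give Ces\`aro summability almost everywhere. Convergence itself was available when the coefficients satisfy the Rademacher--Menshov condition $\sum|c_n|^2\log^2n<\infty$, which suffices for every orthonormal system. Our main result removes the logarithms.

\begin{theorem}\label{main}
If $\tau$ is a Szeg\H{o} measure and $f\in L^2(\tau)$, then $s_nf\to f$ Lebesgue almost everywhere on $[-1,1]$.
\end{theorem}

We record a special case. To our knowledge it is new even for continuous $v$.

\begin{corollary}
If $v$ is integrable and bounded below by a positive constant, then the orthogonal polynomial series of every $f\in L^2(v\,dt)$ converges to $f$ almost everywhere.
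\end{corollary}

It is more convenient to work on $\T=\R/\Z$. Let $d\mu=w\,dx+d\mu_s$ be a finite positive measure on $\T$ with $\mu_s$ singular. Let $\mathcal T_n$ be the space of trigonometric polynomials of degree at most $n$, and let $S_n$ be the orthogonal projection of $L^2(\mu)$ onto $\mathcal T_n$.

\begin{theorem}\label{circle}
If $\log w\in L^1(\T)$ and $f\in L^2(\mu)$, then $S_nf\to f$ Lebesgue almost everywhere.
\end{theorem}

We make no assertion on the support of the singular part. We also neither use nor prove almost everywhere bounds or asymptotics for the polynomials themselves. That is the subject of the nonlinear Carleson problem, for which see \cite{mtt-cantor}, \cite{bd}, \cite{poltoratski}.

The difficulty is that $S_n$ is not a modulated singular integral. Even for $w$ close to $1$ it is an infinite series of iterated Fourier sums with nested frequency constraints (see Appendix I). Thus the coefficient attached to a tile is itself the output of a complicated operator, and this operator changes with the tile. Muscalu, Tao and Thiele met this obstacle in their work on the biest \cite{biest}. Their remedy \cite[Lemma 6.1]{biest} is to use the nesting of tiles to make the inner operator independent of the tile. Size and energy can then be estimated by orthogonality and one bound for one operator. Our proof has a similar step, which treats the whole series at once. In Lemma \ref{decouple} all the operators attached to a tree are replaced by a single projection $S_n$, of which we need only know that it has norm one. A nesting argument also appears in Proposition \ref{energy}.

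Several ingredients are borrowed. Tiles and trees go back to Carleson \cite{carleson} and Fefferman \cite{fefferman}, and the energy estimate follows the $TT^*$ argument of Lacey and Thiele \cite{lt}. The function $Y_J$ in Section \ref{size-sec} is a phase plane projection in the sense of \cite{thiele}. Lemma \ref{jn} is a good-$\lambda$ argument of the kind found in \cite{gehring}, \cite{cp}. Measuring the Szeg\H{o} condition locally with the Poisson kernel is an idea of Bessonov and Denisov \cite{bd}. Theorem \ref{carleson} is not used.

\section{reduction to a maximal estimate}

Theorem \ref{main} follows from Theorem \ref{circle}. Let $\mu$ be the even measure whose image under $t=\cos2\pi x$ is $\tau$. Then $w(x)=\pi|\sin2\pi x|\,v(\cos2\pi x)$, so $\log w\in L^1$. Since $S_n$ commutes with $x\mapsto-x$, it maps $f(\cos2\pi x)$ to $(s_nf)(\cos2\pi x)$.

From now on $\mu$ is as in Theorem \ref{circle}. Norms and inner products are those of $L^2(\mu)$, while $|E|$ and ``a.e.'' refer to Lebesgue measure. We put $e(x):=e^{2\pi ix}$, and $M\nu$ is the uncentered Hardy--Littlewood maximal function of a measure $\nu$. The constants implicit in $\lesssim$ and $\sim$ are absolute.

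Let $\Pi_n:=S_n-S_{n-1}$, with $S_{-1}=0$. For a bounded function $m$ on $\R$ put $m(\N):=\sum_{n\ge0}m(n)\Pi_n$. We say that $F$ has \emph{spectrum} in $E$ if $\Pi_nF=0$ for all $n\notin E$, and we abbreviate $[n-d,n+d]$ to $n\pm d$. Functions with bounded spectrum are trigonometric polynomials, and so are defined everywhere.

Multiplication by an element of $\mathcal T_d$ maps $\mathcal T_n$ into $\mathcal T_{n+d}$, and so does its adjoint. Hence, as is familiar from \cite{cmv},
\begin{equation}\label{band}
\text{multiplication by an element of $\mathcal T_d$ moves the spectrum by at most $d$.}
\end{equation}

Let $\varphi$ equal $1$ on $(-\infty,-2]$, vanish on $[-1,\infty)$, and be linear in between. Define
$$\sigma_{k,n}:=\varphi(2^{-k}(\N-n))f,\qquad F_{k,n}:=\sigma_{k,n}-\sigma_{k+1,n}.$$
Then $F_{k,n}$ has spectrum in $[n-4\cdot2^k,n-2^k]$, and $\sigma_{k,n}=0$ when $n\le2^k$.

Let $P_z(y):=(1-|z|^2)/|1-\bar ze(y)|^2$ be the Poisson kernel. Let $\eps>0$ be a small absolute constant, to be fixed in Lemma \ref{jn}. Until then no implicit constant depends on $\eps$.

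\begin{definition}
A point $x$ is \emph{$\ell$-regular} if $0<w(x)<\infty$ and, for every $k\ge\ell$ and $z=(1-2^{-k})e(x)$,
\begin{equation}\label{regular}
\int\Big(\Big|\frac{w}{w(x)}-1\Big|+\Big|\log\frac{w}{w(x)}\Big|\Big)P_z\,dy+\frac1{w(x)}\int P_z\,d\mu_s\le\eps.
\end{equation}
\end{definition}

By Lebesgue's differentiation theorem, a.e.\ point is $\ell$-regular for all large $\ell$. The estimate that we actually prove is the following.

\begin{theorem}\label{maximal}
Let $\ell\ge10$ and $f\in L^2(\mu)$. Let $G$ be a measurable set of $\ell$-regular points on which $M(|f|^2\mu)\le1$. Then
$$\int_G\big(w^{1/2}\sup_{N\ge0}|\sigma_{\ell,N}|\big)^{25}dx\lesssim1.$$
\end{theorem}

To deduce Theorem \ref{circle}, fix $f$. Let $G_\ell$ be the set of $\ell$-regular points at which $M(|f|^2\mu)\le\ell$. These sets increase to a set of full measure. Theorem \ref{maximal}, applied to $\ell^{-1/2}f$, shows that $\sup_N|\sigma_{\ell,N}|<\infty$ a.e.\ on $G_\ell$. Moreover
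$$|S_Nf-\sigma_{\ell,N}|\le2^{(\ell+1)/2}\Big(\sum_n|\Pi_nf|^2\Big)^{1/2}.$$
The right side is finite $\mu$-almost everywhere, hence a.e., because $w>0$ a.e.

So $\sup_N|S_Nf|<\infty$ a.e.\ for every $f$. By Banach's principle \cite[Chapter 1]{garsia}, the set of $f$ for which $S_Nf$ converges a.e.\ is then closed in $L^2(\mu)$. It contains the trigonometric polynomials, which are dense. The limit is $f$ because $S_Nf\to f$ in norm.

For the rest of the paper we fix $\ell$, $f$ and $G$ as in Theorem \ref{maximal}. We may assume that $G\ne\emptyset$, so that $\|f\|\le1$.

\section{tiles and trees}

For a dyadic interval $J\subset\T$ with center $c_J$ we write $|J|=2^{-k_J}$. We call $J$ \emph{good} if $k_J\ge\ell$ and $J\cap G\ne\emptyset$. Put
$$\rho_J(x):=\frac{|J|}{|e(x)-(1-|J|)e(c_J)|}\sim\Big(1+\frac{\dist(x,J)}{|J|}\Big)^{-1}$$
and define the local norms
$$[F]_{J,a}:=|J|^{-1/2}\|\rho_J^aF\|,\qquad[F]_J:=[F]_{J,9}.$$
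They decrease in $a$, because $\rho_J\le1$. We shall often use the standard bound
\begin{equation}\label{hl}
|J|^{-1}\int\rho_J^2\,d\nu\lesssim\inf_JM\nu.
\end{equation}

Fix a Schwartz function $\kappa\ge0$ with $\kappa(0)>0$, integral one, and Fourier transform supported in $[-1/4,1/4]$. For $k\ge0$ let $\kappa_k$ be the periodization of $2^k\kappa(2^k\cdot)$. It is a trigonometric polynomial of degree at most $2^k/4$. For $1\le a\le9$ we set
\begin{equation}\label{theta}
\theta_{J,a}:=\rho_J^a*\kappa_{k_J}\sim\rho_J^a.
\end{equation}

The operators $m(\N)$ are local only in the following weak sense.

\begin{lemma}\label{weighted}
Let $m$ be real, with $|m|\le1$ and Lipschitz constant at most $|J|$. Then $\rho_Jm(\N)\rho_J^{-1}$ and its adjoint $\rho_J^{-1}m(\N)\rho_J$ have norm at most $3$.
\end{lemma}

\begin{proof}
Let $U$ be multiplication by $e(x)$. By \eqref{band}, $U=U_{-1}+U_0+U_1$, where $U_j=\sum_n\Pi_{n+j}U\Pi_n$ has norm at most one. Since $[m(\N),U_j]=(m(\N)-m(\N-j))U_j$, we get $\|[m(\N),U]\|\le2|J|$. With $z=(1-|J|)e(c_J)$ we have
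$$(U-z)^{-1}m(\N)(U-z)=m(\N)+(U-z)^{-1}[m(\N),U],$$
and $\|(U-z)^{-1}\|\le|J|^{-1}$.
\end{proof}

We fix an integer $k_*>\ell$. No estimate will depend on it.

\begin{definition}
A \emph{tile} is a pair $P=(J,n)$, where $J$ is good, $k_J<k_*$, and $n$ is an integer in $[0,2^{k_*}]$. A real function $m$ is \emph{adapted} to $P$ if $|m|\le1$, its Lipschitz constant is at most $|J|$, and it vanishes outside $n\pm4/|J|$. The \emph{size} of $P$ is
$$\size(P):=\sup\{[m(\N)f]_{J,1}:m\text{ adapted to }P\}.$$
The tile $(I,n)$ \emph{covers} the tile $(J,N)$ if $J\subseteq I$ and $|N-n|\le20/|J|$.
\end{definition}

The multiplier defining $F_{k_J,n}$ is adapted to $(J,n)$. By Lemma \ref{weighted} and \eqref{hl}, all tiles have size at most an absolute constant $C_1$.

\begin{definition}
A \emph{tree} with top $(I,n)$, where $I$ is good, is a family $\Q$ of good subintervals of $I$ with the following property: if $J\in\Q$ and $J'$ is a dyadic interval with $J\subseteq J'\subseteq I$, then $J'\in\Q$.
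\end{definition}

Tails will be summed with the next lemma. It is of a standard type, and its proof is given in Appendix II.

\begin{lemma}\label{packing}
Let $\B$ be a finite family of dyadic intervals such that $\sum_{B\in\B,\,B\subseteq I}|B|\lesssim|I|$ for every dyadic $I$. Suppose that $\|\rho_B^{-5}a_B\|\le|B|^{1/2}$ for $B\in\B$. Then for every dyadic $J$,
$$\Big[\sum_{B\in\B,\ |B|\le|J|}|a_B|\Big]_{J,2}\lesssim1.$$
\end{lemma}

\section{estimates for orthogonal polynomials}\label{op-sec}

Let $\mathcal P_m$ be the space of polynomials of degree at most $m$ in $\zeta=e(y)$. Let $\phi_m$ be the orthonormal polynomials of $\mu$ in this variable. For $q\in\mathcal P_m$ put $q^*(z)=z^m\overline{q(1/\bar z)}$. We use two classical identities \cite[Sections 1.5 and 2.2]{simon}. The first is the Szeg\H{o} recursion: for some $|a_m|<1$,
\begin{equation}\label{recursion}
\binom{\phi_{m+1}(z)}{\phi_{m+1}^*(z)}=\frac1{\sqrt{1-|a_m|^2}}\begin{pmatrix}1&-\bar a_m\\-a_m&1\end{pmatrix}\binom{z\phi_m(z)}{\phi_m^*(z)}.
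\end{equation}
The second is the Christoffel--Darboux identity
\begin{equation}\label{cd}
\Lambda_m(z):=|\phi_m^*(z)|^2-|\phi_m(z)|^2=(1-|z|^2)\sum_{l<m}|\phi_l(z)|^2.
\end{equation}
In particular $\phi_m^*$ has no zeros in the open unit disc.

If $A\in\mathcal P_d$ has no zeros in the open disc, $|\zeta|=1$ and $0<r<1$, then
\begin{equation}\label{radial}
|A(\zeta)|\le r^{-d/2}|A(r\zeta)|.
\end{equation}
This is checked factor by factor, using $|r\zeta-a|^2-r|\zeta-a|^2=(1-r)(|a|^2-r)$.

Throughout this section $J$ is good, and
$$k=k_J,\qquad x\in J\cap G,\qquad r=1-2^{-k},\qquad z=re(x),\qquad d\mu_z=P_z\,d\mu.$$
Note that $P_z\sim|J|^{-1}\rho_J^2$. By \eqref{regular}, $\mu_z(\T)\le(1+\eps)w(x)$. By \eqref{regular}, the subharmonicity of $\log|q|$ and Jensen's inequality, every polynomial $q$ satisfies
\begin{equation}\label{jensen}
w(x)|q(z)|^2\le e^\eps\int|q|^2d\mu_z.
\end{equation}

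Apply \eqref{jensen} to $q(\zeta)=(1-\bar z\zeta)\sum_{l<m}\phi_l(\zeta)\overline{\phi_l(z)}$. Both $q(z)$ and $\int|q|^2d\mu_z$ equal $\Lambda_m(z)$, so $\Lambda_m(z)\lesssim1/w(x)$ for all $m$. In the other direction, $\sum_{l<m}|\phi_l(z)|^2\ge|q(z)|^2/\|q\|^2$ for nonzero $q\in\mathcal P_{m-1}$. Taking $q=\sum_{l<m}(\bar z\zeta)^l$ gives $\Lambda_m(z)\ge(1-r^{2m})^2/(4\mu_z(\T))$. Thus
\begin{equation}\label{lambda}
\Lambda_m(z)\sim1/w(x)\qquad\text{for }m\ge2^k.
\end{equation}

Since $|\phi_m^*|^2=\Lambda_m+|\phi_m|^2$, the upper bound for $\Lambda_m$ and \eqref{cd} show that for any set $\omega$ of $O(2^k)$ indices,
\begin{equation}\label{blocksum}
\sum_{m\in\omega}|\phi_m^*(z)|^2\lesssim2^k/w(x).
\end{equation}
If $y\in3J$, then $P_{re(y)}\sim P_z$, so \eqref{regular} holds at $re(y)$ with $C\eps$ in place of $\eps$. Hence \eqref{blocksum} also holds with $re(y)$ in place of $z$. Combining this with \eqref{radial}, we obtain
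\begin{equation}\label{low}
\sum_{m\le103\cdot2^k}|\phi_m(e(y))|^2\lesssim2^k/w(x)\qquad(y\in3J).
\end{equation}

Since $\mathcal T_n=\zeta^{-n}\mathcal P_{2n}$, the reproducing kernel of $\mathcal T_n$ has diagonal $\sum_{m\le2n}|\phi_m|^2$. Suppose that $F$ has spectrum in $n\pm24\cdot2^k$. Then $\theta_{J,9}F$ has spectrum in $n\pm25\cdot2^k$ by \eqref{band}. The Cauchy--Schwarz inequality therefore gives, for $y\in3J$,
\begin{equation}\label{christoffel}
|F(y)|^2\lesssim|J|\,[F]_J^2\sum_{m\in\omega}|\phi_m(e(y))|^2,\qquad\omega:=\{m\ge0:|m-2n|\le51\cdot2^k\}.
\end{equation}

An individual $\phi_m$ may be large on $J$. The next lemma dominates it by a multiple of a polynomial that is nearly constant there.

\begin{lemma}\label{extremal}
For $m\ge2^k$ there is a polynomial $g_m=\alpha\phi_m^*+\beta\phi_m$ such that
$$\int|g_m-1|^2d\mu_z\le2\eps w(x),\qquad|\alpha|^2-|\beta|^2\gtrsim w(x),$$
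and $|\phi_m|\le4|\phi_m^*(z)|\,|g_m|$ on the unit circle.
\end{lemma}

\begin{proof}
Let $g$ minimize $\int|g|^2d\mu_z$ among $g\in\mathcal P_m$ with $g(z)=1$. Then $g$ is orthogonal in $L^2(\mu_z)$ to all elements of $\mathcal P_m$ vanishing at $z$. One of these is $g-1$, so by \eqref{jensen}
$$\int|g-1|^2d\mu_z=\mu_z(\T)-\int|g|^2d\mu_z\le(1+\eps-e^{-\eps})w(x)\le2\eps w(x).$$
Others are the multiples of $(\zeta-z)(1-\bar z\zeta)$, which equals $\zeta|1-\bar z\zeta|^2$ on the circle. Hence $g$ is orthogonal in $L^2(\mu)$ to $\zeta\mathcal P_{m-2}$. The orthogonal complement of this space in $\mathcal P_m$ is spanned by $\phi_m^*$ and $\phi_m$, so $g=\alpha\phi_m^*+\beta\phi_m$.

On the circle $|g^*-\zeta^m|=|g-1|$. Thus \eqref{jensen} gives $|g^*(z)-z^m|^2\lesssim\eps$. Since $r^m\le1/e$, we have $|g^*(z)|\le1/2$ for small $\eps$.

Put $Q=|\alpha|^2-|\beta|^2$. From $g^*=\bar\alpha\phi_m+\bar\beta\phi_m^*$ we obtain
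$$|g|^2-|g^*|^2=Q\Lambda_m,\qquad Q\phi_m^*=\bar\alpha g-\beta g^*.$$
The first identity at $z$, together with \eqref{lambda}, gives $Q\gtrsim w(x)$. In particular $|\beta|<|\alpha|$. The second identity gives $Q|\phi_m^*(z)|\ge|\alpha|/2$, and also $Q|\phi_m|\le2|\alpha||g|$ on the circle. The last claim follows.
\end{proof}

As a consequence, functions with narrow spectrum cannot concentrate on small parts of a good interval.

\begin{lemma}\label{spread}
For every good $J$ and every integer $n\ge0$ there is a measure $\nu$ with $\nu(\T)\lesssim\eps|J|$ and the following property. If $F$ has spectrum in $n\pm4/|J|$ and $J'\subseteq J$ is dyadic, then
$$[F]_{J'}^2\lesssim[F]_J^2\big(1+\inf_{J'}M\nu\big).$$
\end{lemma}

\begin{proof}
With $\omega$ as in \eqref{christoffel}, let $\nu$ be the restriction to $3J$ of
$$\Big|\frac w{w(x)}-1\Big|dy+\frac{d\mu_s}{w(x)}+|J|\sum_{m\in\omega,\ m\ge2^k}|\phi_m^*(z)|^2|g_m-1|^2d\mu.$$
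Since $P_z\gtrsim|J|^{-1}$ on $3J$, we get $\nu(\T)\lesssim\eps|J|$ from \eqref{regular}, \eqref{blocksum} and Lemma \ref{extremal}.

Use \eqref{low} for $m<2^k$. For $m\ge2^k$ use Lemma \ref{extremal}, the bound $|g_m|^2\le2+2|g_m-1|^2$, and \eqref{blocksum}. On $3J$ this gives
$$|J|\sum_{m\in\omega}|\phi_m|^2d\mu\lesssim dy+d\nu.$$
By \eqref{christoffel} and \eqref{hl}, the contribution of $3J$ to $[F]_{J'}^2$ obeys the stated bound. Outside $3J$ we have $\rho_{J'}\lesssim(|J'|/|J|)\rho_J$, so the remaining contribution is $O([F]_J^2)$.
\end{proof}

\section{John--Nirenberg and Bernstein inequalities}

Iterating Lemma \ref{spread} turns $L^2$ information into high integrability.

\begin{lemma}\label{jn}
The following holds if $\eps$ is a sufficiently small absolute constant. Let $\Q$ be a nonempty tree with top $(I,n)$. For $J\in\Q$ let $L_J$ have spectrum in $n\pm4/|J|$, and assume that $[L_I]_I\le1$. Suppose that for each $J\in\Q$ there is a measure $\nu_J$ with $\nu_J(\T)\le|J|$ and
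$$[L_{J'}-L_J]_{J'}^2\le1+\inf_{J'}M\nu_J\qquad(J'\in\Q,\ J'\subseteq J).$$
Then $V(x):=\sup_{x\in J\in\Q}[L_J]_J$ satisfies $\int_IV^{100}dx\lesssim|I|$.
\end{lemma}

\begin{proof}
Let $D\ge2$ be a constant to be chosen. For $l\ge1$ let $\mathcal J_l$ consist of the maximal $J\in\Q$ with $[L_J]_J^2>D^l$. Such a $J$ differs from $I$. So its parent $\hat J$ lies in $\Q$, and $[L_{\hat J}]_{\hat J}^2\le D^l$.

For $J'\in\Q$ with $J'\subseteq J$, write $L_{J'}=L_{\hat J}+(L_{J'}-L_{\hat J})$. Apply Lemma \ref{spread} to the first term and the hypothesis to the second. We obtain an absolute constant $C_0\ge1$ and a measure $\nu$, independent of $J'$, such that
$$[L_{J'}]_{J'}^2\le C_0D^l+\inf_{J'}M\nu,\qquad\nu(\T)\le C_0(\eps D^l+1)|J|.$$

Take $D=2C_0$. Then $M\nu>C_0D^l$ on every member of $\mathcal J_{l+1}$ contained in $J$. By the Hardy--Littlewood inequality, these members have total length $O((\eps+D^{-l})|J|)$. We now fix $\eps$ and $l_0$ so that this is at most $D^{-51}|J|$ for $l\ge l_0$. Every member of $\mathcal J_{l+1}$ lies in a member of $\mathcal J_l$, so
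$$|\{V^2>D^l\}|\le D^{-51(l-l_0)}|I|\qquad(l\ge l_0).$$
The claim follows.
\end{proof}

For Lebesgue measure, a function with spectrum in $n\pm C/|J|$ is bounded on $J$ by its local norm. Our substitute loses a factor which depends on $n$ but not on the scale.

\begin{lemma}\label{bernstein}
For every tile $T=(I,n)$ there is a function $\Theta_T$ on $I$ with $\int_I\Theta_T^{50}dx\lesssim|I|$ and the following property. If $J\subseteq I$ is dyadic, $x\in J\cap G$, and $F$ has spectrum in $n\pm24/|J|$, then
$$w(x)^{1/2}|F(x)|\lesssim\Theta_T(x)\,[F]_J.$$
\end{lemma}

\begin{proof}
We use the notation of Section \ref{op-sec}, and put $\zeta=e(x)$. By \eqref{christoffel} it suffices to prove
\begin{equation}\label{goal}
w(x)\sum_{m\in\omega}|\phi_m(\zeta)|^2\lesssim2^k\Theta_T(x)^2.
\end{equation}
We shall have $\Theta_T\ge1$, so \eqref{low} gives \eqref{goal} whenever $2n\le52\cdot2^k$. If $2n<2^{k_I}$ this is always the case, and we take $\Theta_T=1$.

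Suppose then that $2n\ge2^{k_I}$. Apply Lemma \ref{extremal} to $I$ with $m=2n$, and divide by $(|\alpha|^2-|\beta|^2)^{1/2}$. This produces
$$h=\alpha\phi_{2n}^*+\beta\phi_{2n},\qquad|\alpha|^2-|\beta|^2=1,\qquad[h]_{I,1}\lesssim1.$$
The function $e(-ny)h(e(y))$ has spectrum $\{n\}$. Apply Lemma \ref{jn} to the tree of all good subintervals of $I$, with every $L_J$ equal to the same small constant multiple of this function. We find that $V(x):=\sup[h]_J$, the supremum taken over good $J$ with $x\in J\subseteq I$, satisfies $\int_IV^{100}\lesssim|I|$. Define $\Theta_T:=(1+V)^2$.

We have
$$\rho_J^2\lesssim\sum_{J\subseteq J'\subseteq I}\Big(\frac{|J|}{|J'|}\Big)^2\rho_{J'}^{18}+\Big(\frac{|J|}{|I|}\Big)^2\rho_I^2,$$
and therefore $[h]_{J,1}\lesssim1+V(x)$. So \eqref{jensen} gives $w(x)|h(z)|^2\lesssim\Theta_T(x)$. This holds at every scale $k\ge k_I$. Letting $k\to\infty$, we also get $w(x)|h(\zeta)|^2\lesssim\Theta_T(x)$.

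It remains to prove \eqref{goal} when $2n>52\cdot2^k$. In this case every $m\in\omega$ exceeds $2^k$. Consider the two vectors of polynomials $(h^*,h)$ and $(\phi_m,\phi_m^*)$, of formal degrees $2n$ and $m$. Call the one of lower degree $u$ and the other $u'$.

The vector $(h^*,h)$ is the image of $(\phi_{2n},\phi_{2n}^*)$ under a constant matrix preserving the form $H(v):=|v_2|^2-|v_1|^2$. So by \eqref{recursion}, $u'=Wu$ for a polynomial matrix $W$ of degree at most $51\cdot2^k$. This matrix satisfies $H(Wv)\ge H(v)$ at each point of the closed disc, with equality on the circle. In particular $(Wv)_2\ne0$ whenever $|v_2|>|v_1|$. Hence $A:=W_{22}$ has no zeros in the closed disc, and $|W_{21}|\le|A|$ there.

On the circle, $W$ preserves $H$, so all entries of $W$ and $W^{-1}$ are at most $|A|$ in modulus. With \eqref{radial} this gives
$$|\phi_m(\zeta)|\le2|A(\zeta)||h(\zeta)|\lesssim|A(z)||h(\zeta)|.$$
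At the point $z$ we have $|u'_2|\ge|A|(|u_2|-|u_1|)$ and $H(u)=\Lambda_{\min(m,2n)}(z)$. Hence, by \eqref{lambda},
$$|A(z)|\le\frac{2|u_2(z)||u'_2(z)|}{\Lambda_{\min(m,2n)}(z)}\lesssim w(x)|h(z)||\phi_m^*(z)|.$$
Altogether $|\phi_m(\zeta)|\lesssim\Theta_T(x)|\phi_m^*(z)|$, and \eqref{goal} follows from \eqref{blocksum}.
\end{proof}

\section{size and energy estimates}\label{size-sec}

Since high moments are at our disposal, any power of $\lambda$ will do in the energy estimate.

\begin{proposition}[Energy estimate]\label{energy}
Let $0<\lambda\le C_1$. Let $Z$ be a set of tiles of size greater than $\lambda$, none of which covers another. Then
$$\sum_{(J,n)\in Z}|J|\lesssim\lambda^{-22}.$$
\end{proposition}

\begin{proof}
Let $P=(J,n)\in Z$. By duality there are a function $m$ adapted to $P$ and a function $g$ with $\|g\|=|J|^{1/2}$ such that $v:=m(\N)(\rho_Jg)$ satisfies $\langle f,v\rangle>\lambda|J|$. By Lemma \ref{weighted}, $\|\rho_J^{-1}v\|\le3|J|^{1/2}$.

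We first improve the decay of $v$. Let $R\ge1$ be a power of two, and put $k'=k_J-\log_2R$. Let $\theta=\kappa_{k'}(\cdot-c_J)/\kappa_{k'}(0)$ if $k'\ge0$, and $\theta=1$ otherwise. Then
$$|\theta|\lesssim R^5\rho_J^5,\qquad|1-\theta|\lesssim\min\big(1,(R\rho_J)^{-1}\big).$$
As $J$ meets $G$, the measure $|f|^2\mu$ gives mass $O(2^i|J|)$ to the set $\{\rho_J\ge2^{-i}\}$. Summing over $i\ge0$ gives $\|(1-\theta)\rho_Jf\|^2\lesssim|J|/R$. Therefore $|\langle f,(1-\theta)v\rangle|\lesssim R^{-1/2}|J|$.

For a suitable $R\sim\lambda^{-2}$, the function $a_P:=\theta v$ thus satisfies
$$\operatorname{Re}\langle f,a_P\rangle\ge\lambda|J|/2,\qquad\|\rho_J^{-5}a_P\|\lesssim R^5|J|^{1/2}.$$
By \eqref{band} it has spectrum in $n\pm5/|J|$.

Let $Z(P)$ be the set of $(J',n')\in Z$ with $|J'|\le|J|$ and $|n'-n|\le10/|J'|$. It contains every $P'=(J',n')\in Z$ with $|J'|\le|J|$ and $\langle a_P,a_{P'}\rangle\ne0$.

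The intervals of the tiles in $Z(P)$ are pairwise disjoint. Indeed, let $(J',n')$ and $(J'',n'')$ be distinct members with $J''\subseteq J'$. Comparing both frequencies with $n$ gives $|n'-n''|\le20/|J''|$. So the first tile covers the second, contrary to hypothesis.

Lemma \ref{packing} now gives
$$\sum_{P'\in Z(P)}|\langle a_P,a_{P'}\rangle|\le\|\rho_J^{-2}a_P\|\,\Big\|\rho_J^2\sum_{P'\in Z(P)}|a_{P'}|\Big\|\lesssim R^{10}|J|.$$
Writing $\Sigma=\sum_Z|J|$ and recalling that $\|f\|\le1$, we conclude that
$$\lambda\Sigma/2\le\Big\|\sum_Pa_P\Big\|\lesssim R^5\Sigma^{1/2}.$$
The claim follows.
\end{proof}

We turn to a single tree. For the rest of this section $\Q$ is a nonempty tree with top $(I,n)$, and every $(J,n)$ with $J\in\Q$ is a tile of size at most $\lambda>0$. In particular $\Q$ is finite. Write $F_k:=F_{k,n}$, and put
$$u_k:=\big(1-\varphi(2^{-k}(\N-n))-\varphi(2^{-k}(n-\N))\big)f.$$
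Then $u_{k+1}-u_k=F_k+F_k^+$, where $F_k^+$ has spectrum in $[n+2^k,n+4\cdot2^k]$. By the definition of size,
\begin{equation}\label{light}
[u_k]_{J,1},\ [u_{k+1}]_{J,1},\ [F_k]_{J,1}\le\lambda\qquad(J\in\Q,\ k=k_J).
\end{equation}

For $k\ge k_I$ let $\Omega_k$ be the union of the members of $\Q$ of length $2^{-k}$. These sets decrease with $k$. Put $\eta_k:=1_{\Omega_k}*\kappa_k$, and for $J\in\Q$ define
$$X_J:=\sum_{k\ge k_J}\eta_kF_k,\qquad Y_J:=\sum_{k\ge k_J}\eta_k(u_{k+1}-u_k).$$
We need to estimate $X_J$, in which every scale carries its own operator and its own cutoff. The sum $Y_J$ is easier, because it almost telescopes. The following identity passes from one to the other by a single projection. It plays the role of \cite[Lemma 6.1]{biest}.

\begin{lemma}[Decoupling]\label{decouple}
For $J\in\Q$ we have $\theta_{J,2}X_J=S_n(\theta_{J,2}Y_J)$. Consequently $[X_J]_{J,2}\lesssim[Y_J]_{J,2}$.
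\end{lemma}

\begin{proof}
For $k\ge k_J$ the product $\theta_{J,2}\eta_k$ has degree at most $2^{k-1}$. By \eqref{band}, $\theta_{J,2}\eta_kF_k$ has spectrum below $n$, and $\theta_{J,2}\eta_kF_k^+$ has spectrum above $n$. So $S_n$ fixes the former and annihilates the latter, for all $k\ge k_J$ at once. The inequality follows from $\|S_n\|\le1$ and \eqref{theta}.
\end{proof}

\begin{proposition}[Tree estimate]\label{tree}
The function
$$V_\Q(x):=\sup_{x\in J\in\Q}[\sigma_{k_I,n}-\sigma_{k_J,n}]_J$$
satisfies $\int_IV_\Q^{100}dx\lesssim\lambda^{100}|I|$.
\end{proposition}

\begin{proof}
We begin with the errors made by smoothing the sets $\Omega_k$. Let $\B$ be the set of $B\in\Q$ that have an adjacent dyadic interval $B'\notin\Q$ of the same length.

Such a $B'$ lies in a maximal dyadic interval $K\notin\Q$ of length at most $|I|$. No dyadic subinterval of $K$ belongs to $\Q$, so $B'$ shares an endpoint with $K$. The intervals $K$ are disjoint, and the $B'$ at one end of a given $K$ form a geometric sequence. Hence for every dyadic $J$,
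$$\sum_{B\in\B,\ B\subseteq J}|B|\lesssim\sum_K|K\cap3J|\lesssim|J|.$$

Put $d_k:=\sum_{B\in\B,\,k_B=k}\rho_B^6$. Every boundary point of $\Omega_k$ is an endpoint of one of these $B$, so
\begin{equation}\label{dk}
|\eta_k-1_{\Omega_k}|\lesssim\big(1+2^k\dist(\cdot,\partial\Omega_k)\big)^{-6}\lesssim d_k.
\end{equation}
(If the boundary is empty, all three terms vanish.) By \eqref{light} and Lemma \ref{packing}, the function
$$E_J:=\sum_{k\ge k_J}d_k\big(|F_k|+|u_{k+1}-u_k|\big)$$
satisfies $[E_J]_{J,2}\lesssim\lambda$.

Next we estimate $Y_J$. Up to an error $O(E_J)$ it equals
$$\sum_{k\ge k_J}1_{\Omega_k}(u_{k+1}-u_k)=\sum_{k\ge k_J}1_{\Omega_k\setminus\Omega_{k+1}}u_{k+1}-1_{\Omega_{k_J}}u_{k_J}.$$
The set $\Omega_k\setminus\Omega_{k+1}$ is a union of dyadic intervals $B$ of length $2^{-k-1}$ whose parents lie in $\Q$. These intervals are pairwise disjoint as $k$ varies, and $\|1_Bu_{k+1}\|\lesssim\lambda|B|^{1/2}$ by \eqref{light}. So Lemma \ref{packing} and \eqref{light} give $[Y_J]_{J,2}\lesssim\lambda$. By Lemma \ref{decouple},
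\begin{equation}\label{xbound}
[X_J]_{J,2}\lesssim\lambda\qquad(J\in\Q).
\end{equation}

Finally, let $L_J:=\sigma_{k_I,n}-\sigma_{k_J,n}=\sum_{k_I\le k<k_J}F_k$. It has spectrum in $n\pm4/|J|$, and $L_I=0$. For $J'\subseteq J$ in $\Q$ we have
$$L_{J'}-L_J=X_J-X_{J'}+\sum_{k_J\le k<k_{J'}}(1-\eta_k)F_k.$$
For each $k$ in this sum, $J'\subseteq\Omega_k$. So every $y\notin\Omega_k$ satisfies $\dist(y,\partial\Omega_k)\le\dist(y,J')$. With \eqref{dk} this shows that $|1-\eta_k|\lesssim\rho_{J'}^{-6}d_k$ everywhere. Hence
$$[L_{J'}-L_J]_{J'}\lesssim[X_{J'}]_{J',2}+\big[|X_J|+E_J\big]_{J',3}.$$

Put $\nu_J:=\rho_J^4(|X_J|+E_J)^2\mu$. Its mass is $O(\lambda^2|J|)$. Since $\rho_{J'}^6\lesssim\rho_{J'}^2\rho_J^4$, the bounds \eqref{hl} and \eqref{xbound} yield
$$[L_{J'}-L_J]_{J'}^2\lesssim\lambda^2+\inf_{J'}M\nu_J.$$
It remains to apply Lemma \ref{jn} to the functions $L_J/(C\lambda)$.
\end{proof}

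\section{proof of Theorem \ref{maximal}}

By monotone convergence it suffices to treat the supremum over $0\le N\le2^{k_*}$, with a bound independent of $k_*$. For such $N$,
$$\sigma_{\ell,N}=\sum_{\ell\le k<k_*}F_{k,N}.$$

Let $\lambda_j:=2^{-j}C_1$ and $Z_0:=\emptyset$. For $j\ge1$, go through the tiles of size greater than $\lambda_j$ in order of decreasing length. Select each one that is not covered by a tile already selected in this round. Covering is symmetric for tiles with the same interval, so no selected tile covers another. Let $Z_j$ consist of the selected tiles together with $Z_{j-1}$.

Then $Z_j$ covers every tile of size greater than $\lambda_j$. By Proposition \ref{energy},
\begin{equation}\label{count}
\sum_{(I,n)\in Z_j}|I|\lesssim2^{22j}.
\end{equation}

For $T=(I,n)\in Z_j$, let $\Q(T,j)$ consist of the dyadic $J\subseteq I$ with the following property: for every dyadic $J'$ with $J\subseteq J'\subseteq I$, the pair $(J',n)$ is a tile of size at most $\lambda_{j-1}$. This is a tree. Define
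$$H_{T,j}:=1_I\,\Theta_T\big(\lambda_{j-1}+V_{\Q(T,j)}\big),$$
where $V_\emptyset:=0$. By Lemma \ref{bernstein}, Proposition \ref{tree} and the Cauchy--Schwarz inequality,
\begin{equation}\label{hbound}
\int H_{T,j}^{25}\,dx\lesssim2^{-25j}|I|.
\end{equation}

We claim that for all $x\in G$ and $0\le N\le2^{k_*}$,
\begin{equation}\label{pointwise}
w(x)^{1/2}|\sigma_{\ell,N}(x)|\lesssim\sum_{j\ge1}\max_{T\in Z_j}H_{T,j}(x).
\end{equation}
By \eqref{count} and \eqref{hbound}, the $L^{25}(dx)$ norm of the right side is $O(\sum_j2^{-j}2^{22j/25})=O(1)$. So the claim implies the theorem.

Fix $x$ and $N$. Let $J_k$ be the dyadic interval of length $2^{-k}$ containing $x$. Let $k_j$ be the least $k\in[\ell,k_*)$ for which $(J_k,N)$ is covered by $Z_j$, and put $k_j=k_*$ if there is none. Then $k_*=k_0\ge k_1\ge\cdots$, and
\begin{equation}\label{small}
\size(J_k,N)\le\lambda_j\qquad(\ell\le k<k_j).
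\end{equation}
If $\ell\le k<\min_jk_j$, then the size is zero, and so $F_{k,N}=0$. It therefore suffices to show, for each $j$ with $k_j<k_{j-1}$, that
\begin{equation}\label{level}
w(x)^{1/2}\Big|\sum_{k_j\le k<k_{j-1}}F_{k,N}(x)\Big|\lesssim H_{T,j}(x),
\end{equation}
where $T=(I,n)\in Z_j$ is a tile covering $(J_{k_j},N)$.

We have $J_{k_j}\subseteq I$ and $|N-n|\le20\cdot2^{k_j}$. So each $F_{k,N}$ in \eqref{level} has spectrum in $n\pm24\cdot2^k$. By \eqref{small} and Lemma \ref{bernstein}, any single term contributes $O(\lambda_{j-1}\Theta_T(x))$.

Put $a:=k_j+5$ and $b:=k_{j-1}-2$. At most seven terms lie outside the range $a\le k<b$. We may thus assume that $a<b$ and consider only this range. Note that $|N-n|\le2^a$.

We check that $J_b\in\Q(T,j)$, which implies that $J_a\in\Q(T,j)$ as well. Otherwise some $(J_k,n)$ with $k_I\le k\le b$ has size greater than $\lambda_{j-1}$. It is then covered by a tile $(I',n')\in Z_{j-1}$. This gives $J_{b+1}\subseteq I'$ and
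$$|N-n'|\le2^a+20\cdot2^b\le20\cdot2^{b+1}.$$
So $(I',n')$ covers $(J_{b+1},N)$, which contradicts $b+1<k_{j-1}$.

Now write, with $L_J=\sigma_{k_I,n}-\sigma_{k_J,n}$ as before,
$$\sum_{a\le k<b}F_{k,N}=(\sigma_{a,N}-\sigma_{a,n})-(\sigma_{b,N}-\sigma_{b,n})+L_{J_b}-L_{J_a}.$$
For $k\in\{a,b\}$ we have $|N-n|\le2^k$. So the multiplier of $\sigma_{k,N}-\sigma_{k,n}$ is adapted to $(J_k,n)$, and hence $[\sigma_{k,N}-\sigma_{k,n}]_{J_k}\le\lambda_{j-1}$. Also $[L_{J_k}]_{J_k}\le V_{\Q(T,j)}(x)$. Applying Lemma \ref{bernstein} to each of the four terms gives \eqref{level}. This proves Theorem \ref{maximal}, and with it Theorems \ref{circle} and \ref{main}. \qed

\section{Appendix I: Connection with the biest}

This appendix is motivation only and is not used in the proofs. Suppose that $d\mu=(1-b)\,dx$ with $b$ real and $\|b\|_\infty<1$. Let $D_n$ be the ordinary Fourier projection onto $\mathcal T_n$, and put $g=(1-b)f$. The defining property of $S_nf$ is that $D_n((1-b)S_nf)=D_ng$. Hence
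$$S_nf=\sum_{j\ge0}(D_nb)^jD_ng,$$
where $b$ acts by multiplication. The $j$-th term is
$$\sum\hat g(\xi_0)\hat b(\xi_1)\cdots\hat b(\xi_j)\,e\big((\xi_0+\dots+\xi_j)x\big),$$
summed over all frequencies with $|\xi_0+\dots+\xi_i|\le n$ for every $0\le i\le j$.

Taking the supremum in $n$ for $j=0$ gives Carleson's operator. For $j=1$ the sum contains the region $0<-\xi_0<\xi_0+\xi_1\le n$, which leads to an operator of bi-Carleson type \cite{bicarleson}. For larger $j$ one meets longer chains of inequalities, as in the biest.

Estimating these terms one by one cannot reach the Szeg\H{o} class, where the series need not converge. Moreover, related iterated integrals with degenerate phases are known to be unbounded \cite{counter}. This is why the decoupling in Lemma \ref{decouple} is carried out for $S_n$ itself.

\section{Appendix II: Proof of Lemma \ref{packing}}

Suppose first that all members of $\B$ lie in one dyadic interval $I$, and assume only that $\|\rho_B^{-3}a_B\|\le|B|^{1/2}$. We show that
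\begin{equation}\label{local}
\Big\|\sum_B|a_B|\Big\|\lesssim|I|^{1/2}.
\end{equation}

The translates $B^s:=B+s|B|$, for integers $s$ with $-1/2<s|B|\le1/2$, partition $\T$. They satisfy $\|1_{B^s}a_B\|\lesssim(1+|s|)^{-3}|B|^{1/2}$.

Fix $s$. The intervals $B^s$ are distinct. If $B^s$ lies in a dyadic interval $K$, then $B$ lies in one of $2|s|+1$ dyadic intervals of length $|K|$. So the $B^s$ contained in $K$ have total length at most $\Gamma|K|$, for an integer $\Gamma\lesssim1+|s|$.

Let generation $l$ consist of those $B^s$ that are strictly contained in exactly $l$ others, and let $\gamma_l$ be its total length. Each generation is a disjoint family. The sequence $\gamma_l$ is nonincreasing, and $\gamma_0\lesssim|I|$. The packing bound, applied inside each interval of generation $l$, gives $\gamma_{l+2\Gamma}\le\gamma_l/2$. Therefore
$$\Big\|\sum_B1_{B^s}|a_B|\Big\|\lesssim(1+|s|)^{-3}\sum_l\gamma_l^{1/2}\lesssim(1+|s|)^{-2}|I|^{1/2}.$$
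Summing in $s$ proves \eqref{local}.

In general, group the intervals $B$ with $|B|\le|J|$ according to the dyadic interval $I\supseteq B$ of length $|J|$. For $B\subseteq I$ we have $\rho_J\lesssim\rho_J(c_I)\rho_B^{-1}$. Applying \eqref{local} to the functions $\rho_B^{-2}a_B$ in each group, we obtain
$$\Big\|\rho_J^2\sum_{|B|\le|J|}|a_B|\Big\|\lesssim\sum_{|I|=|J|}\rho_J(c_I)^2|J|^{1/2}\lesssim|J|^{1/2}.\qquad\qed$$

\end{document}
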